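# Poisson statistics far below the spectral edge for Cauchy and Lévy matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Soshnikov and Fyodorov related the largest singular values of an $m\times n$ Cauchy matrix to a Poisson process. Later work proved Poisson convergence for any fixed number of top singular values. We prove that the same process gives the local statistics, at the scale of individual spacings, down to rank $cn/\log m$. For $\alpha$-stable entries with $\alpha<1$ we obtain Poisson statistics on a positive fraction of the spectrum. This proves the conjecture that Lévy matrices with $\alpha<1$ have Poisson statistics at every sufficiently large fixed energy. The corresponding individual eigenvectors are completely localized.

## 1. Introduction

Let $X$ be standard symmetric $\alpha$-stable with $0<\alpha<2$, so that $\mathbb Ee^{\mathrm iuX}=e^{-|u|^\alpha}$. Its density satisfies
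$$p(x)\asymp(1+|x|)^{-1-\alpha},\qquad p(x)\sim c_\alpha|x|^{-1-\alpha}\quad(|x|\to\infty).\tag{1}$$
The case $\alpha=1$ is the Cauchy law, with $c_1=1/\pi$.

### Previous results

Let $A$ be an $m\times n$ matrix, $m\ge n$, with independent Cauchy entries and singular values $\sigma_a$. Soshnikov and Fyodorov [SF] proved that
$$\mathbb E\prod_a\big(1+z\sigma_a^2/(mn)^2\big)^{-1/2}\to e^{-2\sqrt z/\pi}\qquad(\operatorname{Re}z>0).$$
The limit is the value of the same functional for a Poisson process of intensity $\pi^{-1}x^{-3/2}dx$. In the variable $\sigma$ this intensity is
$$\frac{2mn}{\pi\sigma^2}\,d\sigma.\tag{2}$$

Soshnikov [S1, S2] then proved Poisson convergence for tail index $\alpha<2$. Auffinger, Ben Arous and Péché [ABP] extended it to $\alpha<4$, and Heiny and Mikosch [HM] to general polynomial aspect ratios. Band and sparse matrices are treated in [BP, AT]. All these Poisson limits describe a bounded number of top eigenvalues.

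For symmetric Lévy matrices with $\alpha<1$, Poisson statistics were predicted at all large fixed energies [CB, TBT]. Bordenave and Guionnet list this as an open problem in [BG2, §1]. The best results I know in that regime prove localization in an averaged sense, over windows containing many eigenvalues. They are due to Bordenave and Guionnet [BG1] for $\alpha<2/3$, and to Aggarwal, Bordenave and Lopatto [ABL] for $\alpha<1$. In delocalized regimes, GOE statistics are proved in [ALY].

### New results

The intensity (2) has mass $k$ above $t=2mn/(\pi k)$, and its density at $t$ is $k/t$.

**Theorem 1 (Cauchy matrices).** There is an absolute constant $c>0$ such that the following holds. Suppose $m\ge n\to\infty$, $k\to\infty$ and $k\le cn/\log m$. Put $t=2mn/(\pi k)$. Then
$$\sum_a\delta_{k(\sigma_a/t-1)}$$
converges in distribution to the Poisson process of intensity $1$ on $\mathbb R$. For fixed $K$, the unit singular vectors with $k|\sigma_a/t-1|\le K$ have $\ell^1$ norms bounded in probability.

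**Theorem 2 (Lévy matrices).** Let $0<\alpha<1$. Let $\lambda_a$ be the eigenvalues of the symmetric $n\times n$ matrix whose entries on and above the diagonal are independent copies of $n^{-1/\alpha}X$. Let $\varrho_\alpha$ be the limiting spectral density. There is $E_\alpha<\infty$ such that, for every fixed $E$ with $|E|>E_\alpha$,
$$\sum_a\delta_{n\varrho_\alpha(E)(\lambda_a-E)}$$
converges in distribution to the Poisson process of intensity $1$. For fixed $K$, the unit eigenvectors with $|\lambda_a-E|\le K/n$ have $\ell^1$ norms bounded in probability.

A unit vector $\psi$ carries all but $\|\psi\|_1^2/M$ of its squared mass on its $M$ largest coordinates. The $\ell^1$ bounds therefore give complete localization.

Both theorems follow from a result for general sparsity patterns. Take a finite graph on a vertex set $V$, with $N$ non-loop edges and at most $2\sqrt N$ loops. Suppose each vertex lies in at most $d$ edges. For each edge $e=\{i,j\}$ put $H_{ij}=H_{ji}=X_e$, where the $X_e$ are independent copies of $X$. All other entries of $H$ are zero.

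Let $\lambda_a$ and $\psi_a$ be the ordered eigenvalues and the unit eigenvectors of $H$. For $t>0$ set
$$k=2c_\alpha Nt^{-\alpha},\qquad x_a=k(\lambda_a/t-1),\qquad \xi=\sum_a\delta_{x_a}.$$

**Theorem 3.** There is $C_0=C_0(\alpha)$ with the following property. Consider a sequence of graphs and levels $t$ with $d\to\infty$ and $k\to\infty$, satisfying one of these conditions:

- **(a)** $0<\alpha<1$ and $t\ge C_0d^{1/\alpha}$;
- **(b)** $\alpha=1$, $|V|\le2d$ and $t\ge C_0d\log d$;
- **(c)** $1\le\alpha<2$ and $t\ge C_0d\log^2d$.

Then there is a deterministic sequence $\rho\in[\frac12,\frac32]$ such that, for every nonnegative $f\in C_c^\infty(\mathbb R)$,
$$\mathbb Ee^{-\langle f,\xi\rangle}-\exp\Big(-\rho\int(1-e^{-f})\,dx\Big)\to0 .$$
In cases (b) and (c), $\rho=1$. In case (a), $\rho\to1$ if $t/d^{1/\alpha}\to\infty$. For each fixed $K$, the sum $\sum_{|x_a|\le K}\|\psi_a\|_1$ is bounded in probability.

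Case (a) covers rectangular matrices of any aspect ratio down to rank $cn$. Case (c) includes sparse Cauchy matrices, which were also considered in [SF].

The proof uses exact stability of the entries, and Theorem 2 does not identify the smallest possible $E_\alpha$. The mobility edge is of order $(1-\alpha)^{-1}$ as $\alpha\uparrow1$ [ABL]. This suggests that $n/\log n$ is the correct order in Theorem 1 when $m\asymp n$, but optimality is not proved here.

### Method

Section 2 proves an anti-concentration bound for arbitrary quadratic forms in stable variables. (Densities of Hilbert norms of stable vectors were studied in [Z].) This bound substitutes for diagonal disorder in the fractional moment method of Aizenman and Molchanov [AM], which we apply at real energies in Section 3. The use of a diagonal resolvent entry as a weight in case (a) follows [ABL].

Section 4 counts eigenvalues by varying one entry at a time, using Euler's identity. Related radial derivatives appear in Wegner estimates [HK]. Sections 5 and 6 turn this count into an asymptotic form of Mecke's equation [M] for the Poisson process.

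Constants $C,c$ depend only on $\alpha$ unless stated otherwise. They do not depend on $C_0$, which is taken large. We write $O_P(1)$ and $o_P(1)$ for boundedness and convergence to zero in probability.

## 2. Quadratic forms in stable variables

**Lemma 4.** Let $Z$ be a finite vector with independent symmetric $\alpha$-stable coordinates of arbitrary scales. For every real symmetric matrix $B$, every $v\ne0$ and every $\varepsilon>0$,
$$\mathbb P\big(|Z^TBZ-v|\le\varepsilon|v|\big)\le C\varepsilon .$$

We use the following consequence of Talagrand's inequality [TV]. If $\epsilon$ is uniform on $\{\pm1\}^D$ and $W\subset\mathbb R^D$ is a linear subspace, then
$$\mathbb P\big(|\operatorname{dist}(\epsilon,W)-\sqrt{\operatorname{codim}W}|\ge u\big)\le Ce^{-cu^2}.\tag{3}$$

*Proof.* We may assume $v=1$ and $\varepsilon\le\frac12$.

*Randomization.* Fix $M$. Let $u_1,\dots,u_M$ be independent and uniform on $\pm[1,2]\cup\pm[3,4]$. Put
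$$b_j=j^{-2},\qquad T=\sum_{j\le M}b_j|u_j|^\alpha\in[1,C],\qquad w_j=\operatorname{sgn}(u_j)|u_j|^{\alpha-1}.$$
Let $Z^1,\dots,Z^M$ be independent copies of $Z$, independent of $u$. By stability, $T^{-1/\alpha}\sum_jb_j^{1/\alpha}u_jZ^j$ has the law of $Z$. Conditionally on the $Z^j$, the quadratic form becomes
$$F(u)=T^{-2/\alpha}\,u^TKu$$
for a fixed symmetric matrix $K$. We shall prove, uniformly in $K$, that
$$\mathbb P(|F-1|\le\varepsilon)\le C\varepsilon+Ce^{-cM}.\tag{4}$$
Letting $M\to\infty$ then proves the lemma.

Differentiation gives
$$\partial_jF=2b_jT^{-2/\alpha}\big((Ku)_j/b_j-\tau w_j\big),\qquad \tau=FT^{2/\alpha-1}.\tag{5}$$
When $|F-1|\le\frac12$, we have $\tau\in[\frac12,C_1]$ for a constant $C_1$.

*Many small derivatives are unlikely.* Let $\delta>0$ be a small constant. For $0\le r\le M$, let $\mathcal A_r$ be the event that
$$|(Ku)_j/b_j-\tau w_j|\le\delta\quad\text{for all }j\le r$$
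holds for some $\tau\in[\frac12,C_1]$, after replacing $u_{r+1}$ by some real number. No replacement is made when $r=M$. By construction, $\mathcal A_r$ does not depend on $u_{r+1}$. We claim that
$$\mathbb P(\mathcal A_r)\le Ce^{-cr}.\tag{6}$$

Condition on $u_{r+2},\dots,u_M$. For $\tau'$ in a fixed $\delta$-net of $[\frac12,C_1]$, consider the vectors
$$\big(u_j,\ (Ku)_j/(\tau'b_j)\big)_{j\le r}\in\mathbb R^{2r}.$$
As $u_1,\dots,u_{r+1}$ range over $\mathbb R$, they lie in a linear subspace of dimension at most $r+2$. Since $|w_j|\le4$, on $\mathcal A_r$ the vector $(u_j,w_j)_{j\le r}$ is within $10\delta\sqrt r$ of one of these finitely many subspaces.

Generate $u_j$ by choosing $a_j\in[1,2]$ and $a_j'\in[3,4]$ uniformly, and then choosing uniformly among $\pm a_j,\pm a_j'$. With $z(a)=(a,a^{\alpha-1})$, we can write
$$(u_j,w_j)=\epsilon_j\frac{z(a_j)+z(a_j')}2+\epsilon_j'\frac{z(a_j)-z(a_j')}2$$
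with independent uniform signs $\epsilon_j,\epsilon_j'$. The determinant of $z(a),z(a')$ is $aa'(a'^{\,\alpha-2}-a^{\alpha-2})$. It is bounded away from zero because $\alpha\ne2$.

Thus, given the $a_j,a_j'$, the vector $(u_j,w_j)_{j\le r}$ is the image of a uniform sign vector under a linear map with bounded inverse. On $\mathcal A_r$, that sign vector is within $C\delta\sqrt r$ of one of $O(1/\delta)$ fixed subspaces of codimension at least $r-2$. Choose $\delta$ so that $C\delta\le\frac12$. Then (3) gives (6).

*Integration in one variable.* Fix all coordinates except $x=u_j>0$. An equation $F=v'$ has the form
$$Q(x)-v'(b_jx^\alpha+T_0)^{2/\alpha}=0,$$
where $Q$ has degree at most two. The third derivative of the left side is $x^{\alpha-3}(b_jx^\alpha+T_0)^{2/\alpha-3}$ times a polynomial of degree at most two in $x^\alpha$.

If that polynomial is nonzero, Rolle's theorem gives at most five solutions. Otherwise the equation has at most two solutions or holds identically. The same applies to $x<0$. So each level of $F$ contains at most ten points with $\partial_jF\ne0$, and change of variables gives
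$$\operatorname{Leb}\{x:|F-1|\le\varepsilon,\ |\partial_jF|\ge cj^{-2}\}\le Cj^2\varepsilon.\tag{7}$$

On $\{|F-1|\le\varepsilon\}$, let $r+1$ be the first index at which the bracket in (5) exceeds $\delta$ in absolute value. Then $\mathcal A_r$ holds and $|\partial_{r+1}F|\ge c(r+1)^{-2}$. If there is no such index, $\mathcal A_M$ holds. Integrating over $u_{r+1}$ first and using (6) and (7),
$$\mathbb P(|F-1|\le\varepsilon)\le Ce^{-cM}+C\varepsilon\sum_{r\ge0}(r+1)^2e^{-cr}.$$
This is (4). ∎

## 3. Fractional moments at real energies

For $\lambda>0$ put $h=H/\lambda$ and $R=R(\lambda)=(h-1)^{-1}$. A superscript $(i)$ means that vertex $i$ is deleted. Each principal minor of $h-1$ is a nonzero polynomial in the entries. So, almost surely, all these resolvents exist and have nonzero diagonal entries.

Schur's formulas give
$$-\frac1{R_{ii}}=1-h_{ii}+\sum_{l,l'\ne i}h_{il}R^{(i)}_{ll'}h_{il'},\qquad R_{ij}=-R_{ii}\sum_{l\ne i}h_{il}R^{(i)}_{lj}\quad(i\ne j).\tag{8}$$
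Completing the square in one entry $x=h_{il}$, $l\ne i$, gives
$$-1/R_{ii}=g\,(x-x_0)^2-1/R^{(l)}_{ii},\qquad g=R^{(i)}_{ll},\tag{9}$$
where $x_0$ does not depend on $x$.

Write $\mathbb E_i$ for expectation over row $i$ with the other entries fixed. Write $p_y$ for the density of $yX$, and $l\sim i$ when $\{i,l\}$ is an edge.

**Lemma 5.** Let $0<\beta<1$.

1. We have $\mathbb E_i|R_{ii}|^\beta\le C/(1-\beta)$. This remains true if the entries of row $i$ are given arbitrary scales.
2. Let $a_l\in\{0,1\}$, and let $\varphi_l\ge0$ be even and nondecreasing on $[0,\infty)$. Then
$$\mathbb E_i\Big[|R_{ii}|^\beta\prod_{l\sim i}\big(a_l+\varphi_l(h_{il})\big)\Big]\le\frac C{1-\beta}\prod_{l\sim i}\big(a_l+C\,\mathbb E\varphi_l(h_{il})\big).$$

*Proof.* The conditional probability that $|1/R_{ii}|\le\varepsilon$ is at most $C\varepsilon$. On $\{|h_{ii}|\le\frac12\}$ this follows from (8) and Lemma 4. On the complement, integrate over $h_{ii}$ and use $p_y(x)\le C/|x|$. This proves part 1.

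By (1), for every $y\ge0$,
$$\mathbf 1_{|x|>y}\,p_{1/\lambda}(x)\le C\,\mathbb P(|X|>\lambda y)\,p_{\max(y,1/\lambda)}(x).$$
Almost everywhere, each $\varphi_l$ is a mixture of such indicators. Hence $(a_l+\varphi_l)p_{1/\lambda}$ is dominated by a mixture of densities $p_y$ with total mass $a_l+C\mathbb E\varphi_l(h_{il})$. Apply part 1 to each product of these densities. ∎

From now on we assume the hypotheses of Theorem 3, with $d$ large. In all three cases $dt^{-\alpha}\le C$. Put $L=\log d$, and define $s$ and $q$ as follows.

- In case (a), $s\in(\alpha,1)$ is a constant chosen below, and $q=\lambda^{-\alpha}$.
- In cases (b) and (c), $s=1-1/L\ge\frac34$ and $q=L^2\lambda^{-s}$.

We write $\|v\|_s^s=\sum_i|v_i|^s$, so that $\|v\|_2\le\|v\|_1\le\|v\|_s$. The coordinate vectors are denoted $\mathbf e_j$.

**Proposition 6.** For $\lambda\ge t/2$, on the graph and on each of its subgraphs,
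$$\mathbb E\|R\mathbf e_j\|_s^s\le C,\qquad \mathbb E|R_{ij}|^s\le Cq\quad(i\ne j).\tag{10}$$
Moreover, with tail bounds depending only on $\alpha$,
$$1/R_{ii}=-1+O_P(d^{1/\alpha}/\lambda).\tag{11}$$

*Proof.* In cases (a) and (c) we find quantities $U(i,j)\ge\mathbb E|R_{ij}|^s$ that satisfy, on every subgraph,
$$U(j,j)\le CD,\qquad U(i,j)\le Cq\sum_{l\sim i,\,l\ne i}U^{(i)}(l,j)\quad(i\ne j).\tag{12}$$
Here $D=1$ in case (a). In case (c), $D$ is the maximum of $\mathbb E|R_{jj}|^s$ over vertices and subgraphs.

There are at most $d^r$ paths of length $r$ ending at $j$, and at most $d^{r-1}$ of them start at a given $i$. So when $dq$ is small, iterating (12) gives
$$\mathbb E\|R\mathbf e_j\|_s^s\le CD,\qquad \mathbb E|R_{ij}|^s\le CqD\quad(i\ne j).\tag{13}$$

**Case (a).** Let $\theta\in[\alpha,\frac{1+\alpha}2]$ and $\beta=\frac{3+\alpha}4$. Fix $l\sim i$ with $l\ne i$. Let $\mathbb E_{i,y}$ denote $\mathbb E_i$ with the density of $h_{il}$ replaced by $p_y$. Put $Y=y^2|g|$, with $g$ as in (9).

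A set of the form $\{x:|g(x-x_0)^2+A|\le Y^{1/2}\}$ has length at most $CY^{1/4}|g|^{-1/2}$. Since $p_y\le C/y$, the event $|R_{ii}|>Y^{-1/2}$ has probability at most $CY^{-1/4}$ under this law. Lemma 5(1) and Hölder's inequality give
$$\mathbb E_{i,y}|R_{ii}|^\theta\le\min\big(C,\ Y^{-\theta/2}+CY^{-(1-\theta/\beta)/4}\big)\le C\min(1,Y^{-\gamma})$$
for some $\gamma=\gamma(\alpha)>0$.

Choose $s\in(\alpha,\frac{1+\alpha}2)$ so that $\chi=(s-\alpha)/2<\gamma$. On $y\le|x|<2y$ we have $p_{1/\lambda}(x)\le C(\lambda y)^{-\alpha}p_y(x)$. Therefore
$$\mathbb E_i\big[|h_{il}|^s|R_{ii}|^\theta\big]\le C\lambda^{-\alpha}\sum_{y\in2^{\mathbb Z}}y^{2\chi}\min\big(1,(y^2|g|)^{-\gamma}\big)\le Cq\,|R^{(i)}_{ll}|^{-\chi}.$$
Use this with $\theta=s$ and $\theta=s-\chi$ in (8). We obtain (12) for
$$U(i,j)=\mathbb E\big[|R_{ij}|^s(1+|R_{ii}|^{-\chi})\big].$$
The bound $U(j,j)\le C$ follows from Lemma 5(1). Since $dq\le CC_0^{-\alpha}$, (13) proves (10).

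**Cases (b) and (c): common estimates.** Put $\mu=L\lambda^{-s}$ and $\kappa=d\mu$. By (1), $\mathbb E|h_{il}|^s\le C\mu$. Since $d^{1-s}=\exp(1)$, the number $\kappa$ is as small as we wish when $C_0$ is large. In case (c) the same is true of $dq=L\kappa$.

Lemma 5 gives
$$\mathbb E_i\big[|R_{ii}|^s|h_{il}|^s\big]\le CL\mu=Cq.$$
So the recursion in (12) holds for $U(i,j)=\mathbb E|R_{ij}|^s$ in both cases. In particular, all these moments are finite.

Let $\delta=2^{-8}$, $v(x)=\min(|x|,\delta)^s$ and $b=8\log L$. Define
$$S_i=\sum_lv(h_{il}),\qquad B_i=\#\{l:|h_{il}|>\delta\},\qquad \Omega_i=B_i+e^{b(S_i-1/2)}.$$
The equation $R_{ij}=\sum_lh_{il}R_{lj}-\mathbf 1_{i=j}$ implies
$$|R_{ij}|^s\le\mathbf 1_{i=j}+\sum_lv(h_{il})|R_{lj}|^s+B_i|R_{ij}|^s.$$
(If $B_i\ge1$, this is trivial.) Sum over $i$ and use $S_i\le\frac12+e^{b(S_i-1/2)}$. This gives
$$\|R\mathbf e_j\|_s^s\le2+2\sum_i\Omega_i|R_{ij}|^s.\tag{14}$$

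We have $e^{bv}\le L^{1/8}$ and $e^{bv}-1\le bv+b^2L^{1/8}v^2$. The density of $h_{il}$ is at most $C/(\lambda x^2)$, and $2s\ge\frac32$. Hence
$$d\,\mathbb Ev(h_{il})\le C\kappa,\qquad d\,\mathbb Ev(h_{il})^2+d\,\mathbb P(|h_{il}|>\delta)\le Cd/\lambda\le C/L.$$
For small $\kappa$ it follows that
$$e^{-b/2}\prod_{l\sim i}\big(1+C\,\mathbb E(e^{bv(h_{il})}-1)\big)\le Ce^{-b/2+Cb\kappa}\le CL^{-2}.$$
Apply Lemma 5(2) to the exponential in $\Omega_i$ and to each indicator in $B_i$. We obtain
$$\mathbb E_i\big[\Omega_i|R_{ii}|^s\big]\le C,\qquad \mathbb E_i\big[(\Omega_i-\mathbf 1_{|h_{il}|>\delta})|R_{ii}|^s|h_{il}|^s\big]\le C\mu.\tag{15}$$
In the second estimate the factor $e^{bv(h_{il})}$ was bounded by $L^{1/8}$.

**Case (c).** The indicator omitted in (15) contributes at most $Cq$. Hence $\mathbb E_i[\Omega_i|R_{ii}|^s|h_{il}|^s]\le Cq$. For $i\ne j$, expand $R_{ij}$ by (8) and then iterate (12). This gives
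$$\sum_{i\ne j}\mathbb E\big[\Omega_i|R_{ij}|^s\big]\le CD\sum_{r\ge1}(Cdq)^r\le Cdq\,D.$$
By (14) and (15), $D\le C+Cdq\,D$. Since $dq$ is small, $D\le C$, and (13) proves (10).

**Case (b).** Here we need a better bound for the omitted indicator. Since $\int|x^2\pm1|^{-s}dx\le CL$, formula (9) gives
$$\begin{aligned}\mathbb E_i\big[\mathbf 1_{|h_{il}|>\delta}|h_{il}|^s|R_{ii}|^s\big]&\le\frac C\lambda\,\mathbb E_i\int\big|gx^2-1/R^{(l)}_{ii}\big|^{-s}dx\\&\le\frac{CL}\lambda|g|^{-1/2}\,\mathbb E_i|R^{(l)}_{ii}|^{s-1/2}\le C\mu|g|^{-1/2}.\end{aligned}$$
The last step is Lemma 5(1), with an exponent at most $\frac12$. Combine this with (15), (8) and $|g|^{-1/2}\le1+|g|^{-s}$. For $i\ne j$ we get
$$\mathbb E\big[\Omega_i|R_{ij}|^s\big]\le C\mu\sum_{l\sim i,\,l\ne i}\Big(\mathbb E|R^{(i)}_{lj}|^s+\mathbb E\big|R^{(i)}_{lj}/R^{(i)}_{ll}\big|^s\Big).$$

Let $\Lambda<\infty$ be the maximum of $\mathbb E\|R\mathbf e_j\|_s^s$ over vertices and subgraphs. The first terms sum to at most $\Lambda$. The second term equals $1$ if $l=j$. Otherwise it is at most $C\mu\Lambda$, by (8) and independence. So the right side is at most $C\mu(1+\Lambda)$.

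Now sum over the at most $2d$ vertices $i$. By (14) and (15),
$$\Lambda\le C+C\kappa(1+\Lambda),$$
so $\Lambda\le C$. One step of (12) gives the second bound in (10).

**Proof of (11).** Put
$$h_*=\max_l|h_{il}|,\qquad Z=\sum_{l\ne i}|h_{il}|^s\|R^{(i)}\mathbf e_l\|_s^s.$$
By (8), $|1/R_{ii}+1|\le h_*(1+Z^{1/s})$. By (1), $\mathbb P(h_*>y)\le Cd(\lambda y)^{-\alpha}$.

It remains to see that $Z=O_P(1)$. In cases (b) and (c), independence and (10) give $\mathbb EZ\le C\kappa$. In case (a) they give
$$\mathbb E[Z;\,h_*\le K]\le Cd\lambda^{-\alpha}K^{s-\alpha},$$
which suffices together with the tail bound on $h_*$. ∎

We record two consequences. Since $q\to0$,
$$R_{ii}=O_P(1),\qquad 1/R_{ii}=O_P(1),\qquad R_{ij}=o_P(1)\quad(i\ne j).\tag{16}$$
For $\lambda\in[t/2,2t]$, the resolvent identity, Cauchy–Schwarz and (10) give, with uniform tail bounds,
$$R_{ii}(\lambda)-R_{ii}(t)=O_P(|\lambda/t-1|).\tag{17}$$

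## 4. Counting eigenvalues one entry at a time

Let $H^{e,r}$ be $H$ with $X_e$ replaced by $r$. Given $\lambda>0$, call $r$ a *root* of $e$ if $\lambda$ is an eigenvalue of $H^{e,r}$. The roots do not depend on $X_e$.

Let $e=\{i,j\}$ with $i\ne j$. Exclude the finitely many $\lambda$ that are eigenvalues of $H^{(i)}$, $H^{(j)}$ or $H^{(ij)}$. The Schur complement of $H^{e,r}/\lambda-1$ onto $\{i,j\}$ is
$$\begin{pmatrix}1/R^{(j)}_{ii}&r/\lambda-b\\ r/\lambda-b&1/R^{(i)}_{jj}\end{pmatrix},\tag{18}$$
where $b$ now denotes a real number independent of $r$. Put $\Pi=R^{(j)}_{ii}R^{(i)}_{jj}$. There are no roots if $\Pi<0$. If $\Pi>0$ there are two, given by
$$r_\pm/\lambda=b\pm\Pi^{-1/2}.$$

At a root the eigenvalue $\lambda$ is simple, and its unit eigenvector $\psi=\psi^{e,r}$ has $\psi_i\psi_j\ne0$. The derivative of the eigenvalue in $r$ is $2\psi_i\psi_j$. Denote its sign by $\varsigma_r$.

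For a loop at $i$, exclude the eigenvalues of $H^{(i)}$. There is then one root,
$$r/\lambda=1+\sum_{l,l'\ne i}h_{il}R^{(i)}_{ll'}h_{il'}.$$
The eigenvalue is again simple, and $\varsigma_r=1$.

In the rest of the proof of Theorem 3, $x$ lies in a fixed compact interval and $\lambda=t(1+x/k)$. All estimates are uniform in $x$. The symbols $\hat{\mathbb P}$, $\hat{\mathbb E}$, $O_P$ and $o_P$ refer to $H$ together with an independent, uniformly chosen non-loop edge $e=\{i,j\}$. Give each root the signed weight
$$\omega_r=\frac t\lambda\cdot\frac{t^\alpha\,\varsigma_r\,r\,p(r)}{2c_\alpha}.$$

**Lemma 7.** Let $\Phi(x,H)$ be measurable, with $|\Phi|\le1$, and suppose it vanishes for $x$ outside a bounded interval $J$. Then
$$\mathbb E\sum_a\Phi(x_a,H)=\int_J\hat{\mathbb E}\sum_r\omega_r\,\Phi(x,H^{e,r})\,dx+O(|J|k^{-1/2}).$$

*Proof.* Each ordered eigenvalue is a Lipschitz, positively homogeneous function of the entries. Euler's identity therefore gives $\lambda_a=\sum_eX_e\,\partial_e\lambda_a$ almost surely.

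Insert $1=\lambda_a^{-1}\sum_eX_e\,\partial_e\lambda_a$ into the left side. In the term for $e$, change variables from $X_e$ to $\lambda_a$ by the one-dimensional area formula. Summing over $a$ gives the exact identity
$$\mathbb E\sum_a\Phi(x_a,H)=\sum_e\int\frac{d\lambda}\lambda\;\mathbb E\sum_r\varsigma_r\,r\,p(r)\,\Phi(x,H^{e,r}).$$
All terms are absolutely integrable, since there are at most two roots and $|r|p(r)\le C$. Applied to the indicator of a multiple eigenvalue, this identity also shows that positive eigenvalues are almost surely simple.

We have $d\lambda=(t/k)\,dx$ and $N/k=t^\alpha/(2c_\alpha)$. So the non-loop edges give the main term.

For a loop, Lemma 4 gives
$$\mathbb E\,|r|p(r)\le C\,\mathbb E|r|^{-\alpha/2}\le Ct^{-\alpha/2}.$$
The loops therefore contribute at most $C|J|k^{-1}\sqrt N\,t^{-\alpha/2}\le C|J|k^{-1/2}$. ∎

Define the continuous function
$$w(u,v)=-\operatorname{sgn}(u)\,(uv)_+^{\alpha/2}.$$
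Note that $w(-1,-1)=1$.

**Lemma 8.** For every event $\mathcal B$,
$$\hat{\mathbb E}\Big[\mathbf 1_{\mathcal B}\sum_r|\omega_r|\Big]\le C\,\hat{\mathbb P}(\mathcal B)^c+o(1),\tag{19}$$
with an error independent of $\mathcal B$. Moreover,
$$\sum_r\omega_r=w\big(R_{ii}(t),R_{jj}(t)\big)+o_P(1),\qquad \max_r\|\psi^{e,r}\|_s=O_P(1).\tag{20}$$

*Proof.* If $|b|\le\frac12\Pi^{-1/2}$, then $|\lambda/r_\pm|\le2\Pi^{1/2}$.

Otherwise $|r_\pm/\lambda|\le3|b|$. Let $R^0$ be the resolvent with the edge $e$ deleted. Inverting (18) at $r=0$ gives $|R^0_{ij}|=|b|\lambda^2/|r_+r_-|$. Hence $|\lambda/r_\pm|\le3|R^0_{ij}|$.

By (1), $|r|p(r)\le C|r|^{-\beta}$ for every $\beta\in[0,\alpha]$. Use the exponent $\alpha$ in the first case and $\beta=\min(\alpha,s)$ in the second. Then
$$\sum_r|\omega_r|\le C|\Pi|^{\alpha/2}+C\lambda^{\alpha-\beta}|R^0_{ij}|^\beta .$$

The two factors of $\Pi$ are independent given $H^{(ij)}$. Since $\alpha/2<1$, Lemma 5(1) shows that the first term has a bounded moment of some order greater than one.

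By (10), the second term has expectation at most $Cq^{\alpha/s}$ in case (a), and at most $CL^2\lambda^{\alpha-2s}$ in cases (b) and (c). Both bounds tend to zero; for the latter, use $s\to1$, $\alpha<2$ and $\lambda\ge d$. Hölder's inequality gives (19).

For (20), put $y=(r-X_e)/\lambda$. The rank-two determinant formula shows that $r$ is a root exactly when
$$(1+yR_{ij})^2=y^2R_{ii}R_{jj}.$$
There are no roots if $R_{ii}R_{jj}<0$. On the event $R_{ii}R_{jj}>0$, by (16), outside an event of vanishing probability there are two roots, and
$$r/\lambda=\pm(R_{ii}R_{jj})^{-1/2}+o_P(1).$$

The eigenvector equation reads
$$\psi=-y\,(\psi_jR\mathbf e_i+\psi_iR\mathbf e_j).$$
With (10), this gives $\|\psi\|_s=O_P(1)$. Its $i$th coordinate is $(1+yR_{ij})\psi_i=-yR_{ii}\psi_j$. So, outside an event of vanishing probability, $\varsigma_r\operatorname{sgn}(r)=-\operatorname{sgn}(R_{ii})$.

By the asymptotic in (1), each root has weight $\frac12w(R_{ii},R_{jj})+o_P(1)$. Finally, (17) lets us replace $\lambda$ by $t$. ∎

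Apply Lemmas 7 and 8 first to $\Phi=\mathbf 1_J(x)$. Then apply them to the indicator that $x\in J$ and the corresponding eigenvector has $\|\psi\|_s>M$, and let $M\to\infty$. We obtain
$$\mathbb E\,\xi(J)\le C|J|,\qquad \sum_{x_a\in J}\|\psi_a\|_s^s=O_P(1).\tag{21}$$
The second bound proves the eigenvector assertion of Theorem 3.

## 5. Inserting an eigenvalue

Let $\xi^{e,r}$ be the rescaled eigenvalue process of $H^{e,r}$. The next lemma says that moving $X_e$ to a root adds the point $x$ and asymptotically leaves the nearby points in place.

**Lemma 9.** For $f\in C_c^\infty(\mathbb R)$, simultaneously for the roots $r$ of $e$,
$$\langle f,\xi^{e,r}\rangle=\langle f,\xi\rangle+f(x)+o_P(1).$$

*Proof.* **Step 1: nearby eigenvectors are small on $e$.** Put $v_a=(\psi_a(i),\psi_a(j))^T$. A given vertex belongs to $e$ with probability at most $d/N$, and $e$ is independent of $H$. So (21) gives, for fixed $K$,
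$$\sum_{|x_a|\le K}|v_a|^s=O_P(d/N).$$

Also $k(d/N)^{1/s}\to0$. Indeed, $kd/N=2c_\alpha dt^{-\alpha}$. In cases (b) and (c) this tends to zero, and $1/s\ge1$. In case (a) it is bounded, $d/N\to0$, and $s<1$ is fixed. Therefore
$$k^2\sum_{|x_a|\le K}|v_a|^2=o_P(1).\tag{22}$$

**Step 2: the resolvent on $e$ is nearly affine.** The $\{i,j\}$ block of $(H/t-1-\zeta/k)^{-1}$ is
$$G(\zeta)=k\sum_a\frac{v_av_a^T}{x_a-\zeta}.$$
Put
$$W=kG'(x)=k^2\sum_a\frac{v_av_a^T}{(x_a-x)^2}.$$
This is the corresponding block of $t^2(H-\lambda)^{-2}$. By (10), $\|W\|=O_P(1)$.

For a unit vector $u$ supported on $\{i,j\}$, Cauchy–Schwarz gives
$$u^TWu\ge t^2/\|(H-\lambda)u\|_2^2.$$
Rows $i$ and $j$ of $H/t$ have $\ell^2$ norm $O_P(1)$, by (1) and $dt^{-\alpha}\le C$. Hence $\|W^{-1}\|=O_P(1)$.

For fixed nonreal $\zeta$ we claim that
$$k\big(G(\zeta)-G(x)\big)=(\zeta-x)W+o_P(1),\qquad kG'(\zeta)=W+o_P(1).\tag{23}$$
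The first bound in (21) shows that $1/\min_a|x_a-x|=O_P(1)$. So, by (22), the terms with $|x_a|\le K$ contribute $o_P(1)$ to each side. For the other terms, $(x_a-x)/(x_a-\zeta)=1+O(1/K)$, so their total error is $O(\operatorname{tr}W/K)$. Letting $K\to\infty$ proves (23).

**Step 3: the determinant gains one zero.** Let $y=(r-X_e)/t$, which is almost surely nonzero. Let $S=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ and $z=t(1+\zeta/k)$. Then
$$\frac{\det(H^{e,r}-z)}{\det(H-z)}=-y^2\Delta(\zeta),\qquad \Delta(\zeta)=\det\big(S/y+G(\zeta)\big).$$

The real symmetric matrix $P=S/y+G(x)$ is singular, because $r$ is a root. Thus its adjugate is $\nu uu^T$ for a real unit vector $u$, where
$$|\nu|=\|P\|\ge|G_{11}(x)|=(t/\lambda)|R_{ii}|.$$
By (16), $1/\nu=O_P(1)$.

For $2\times2$ matrices, $\det(P+Q)=\det P+\operatorname{tr}(\operatorname{adj}(P)Q)+\det Q$. Using (23), we get
$$\frac{k\Delta(\zeta)}\nu=(\zeta-x)\,u^TWu+o_P(1),\qquad \frac{k\Delta'(\zeta)}\nu=u^TWu+o_P(1).$$
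Since $\|W^{-1}\|=O_P(1)$, it follows that
$$\mathcal S(\zeta):=\int\frac{(\xi^{e,r}-\xi-\delta_x)(dv)}{\zeta-v}=\frac{\Delta'(\zeta)}{\Delta(\zeta)}-\frac1{\zeta-x}=o_P(1).$$

**Step 4: test functions.** The resolvents of $H^{e,r}$ and $H$ differ by a matrix of rank at most two. Hence $|\mathcal S(\zeta)|\le C/|\operatorname{Im}\zeta|$ deterministically.

Take a compactly supported extension $\tilde f$ of $f$ to $\mathbb C$ with $|\bar\partial\tilde f|\le C_f|\operatorname{Im}\zeta|$. The Cauchy–Pompeiu formula gives
$$|\langle f,\xi^{e,r}-\xi-\delta_x\rangle|\le C_f\int_{\operatorname{supp}\tilde f}|\operatorname{Im}\zeta|\,|\mathcal S(\zeta)|\,d^2\zeta.$$
The expectation of the right side, summed over the at most two roots, tends to zero by dominated convergence. ∎

## 6. Proofs of the theorems

Put $\rho=1$ in cases (b) and (c). In case (a), put
$$\rho=\hat{\mathbb E}\,w\big(R_{ii}(t),R_{jj}(t)\big).$$
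In case (a), this random variable is bounded in $L^{s/\alpha}$ by (10), and $s/\alpha>1$. By (11), $\rho$ is therefore arbitrarily close to $1$ when $d^{1/\alpha}/t$ is small enough. This gives the assertions about $\rho$ in Theorem 3.

**Lemma 10.** Uniformly over measurable $F=F(H)$ with $|F|\le1$,
$$\hat{\mathbb E}\Big[F\sum_r\omega_r\Big]=\rho\,\mathbb EF+o(1).$$

*Proof.* In cases (b) and (c), $d^{1/\alpha}/t\to0$. By (11) and (20), $\sum_r\omega_r\to1$ in probability. By (19), the convergence also holds in $L^1$.

In case (a), the approximation in (20) holds in $L^1$, by (19) and the moment bound above. It remains to show that
$$\frac1N\sum_{\{i,j\}}w\big(R_{ii}(t),R_{jj}(t)\big)-\rho\to0\quad\text{in }L^1,$$
where the sum is over non-loop edges.

Let $R^\eta=(H/t-1-\mathrm i\eta)^{-1}$. Then $|R^\eta_{ii}-R_{ii}(t)|\le\eta\|R(t)\mathbf e_i\|_2^2$. By (10) and uniform integrability, we may replace each summand by
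$$\tilde w(\operatorname{Re}R^\eta_{ii},\operatorname{Re}R^\eta_{jj})$$
with arbitrarily small $L^1$ error. Here $\tilde w$ is a fixed bounded Lipschitz function and $\eta>0$ is fixed.

Changing one entry of $H/t$ by $u$ changes $R^\eta$ by at most $C_\eta\min(1,|u|)$ in trace norm. The trace norm bounds the sum of the absolute diagonal entries. So the modified average changes by at most $C_{\eta,\tilde w}(d/N)\min(1,|u|)$.

Since $\mathbb E\min(1,X^2/t^2)\le Ct^{-\alpha}$, the Efron–Stein inequality bounds the variance of the modified average by
$$C_{\eta,\tilde w}\,N(d/N)^2t^{-\alpha}\le C_{\eta,\tilde w}\,d/N\to0 .$$
This proves the lemma. ∎

**Proof of Theorem 3.** For $u\in[0,1]$ let $\phi(u)=\mathbb Ee^{-u\langle f,\xi\rangle}$. Apply Lemma 7, then Lemma 9 together with (19), and then Lemma 10. Uniformly in $u$,
$$\begin{aligned}-\phi'(u)&=\mathbb E\sum_af(x_a)\,e^{-u\langle f,\xi\rangle}\\&=\int f(x)\,\hat{\mathbb E}\sum_r\omega_r\,e^{-u\langle f,\xi^{e,r}\rangle}\,dx+o(1)\\&=\int f(x)e^{-uf(x)}\,\hat{\mathbb E}\Big[e^{-u\langle f,\xi\rangle}\sum_r\omega_r\Big]dx+o(1)\\&=\rho\,\phi(u)\int fe^{-uf}\,dx+o(1).\end{aligned}$$
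Since $\phi(0)=1$, integrating this differential equation gives
$$\phi(1)=\exp\Big(-\rho\int(1-e^{-f})\,dx\Big)+o(1).$$
The eigenvector bound was proved in (21). ∎

By (21), the processes $\xi$ are tight. Convergence of these Laplace functionals therefore implies convergence in distribution for the vague topology.

**Proof of Theorem 1.** Apply case (b) to
$$H=\begin{pmatrix}0&A\\A^T&0\end{pmatrix},\qquad d=m,\quad N=mn,\quad |V|=m+n\le2d.$$
The positive eigenvalues of $H$ are the singular values of $A$. The eigenvectors consist of the left and right singular vectors divided by $\sqrt2$. The two definitions of $k$ agree. If $c=2/(\pi C_0)$, then $k\le cn/\log m$ gives $t\ge C_0m\log m$. ∎

**Proof of Theorem 2.** By symmetry, assume $E>E_\alpha:=C_0$. Apply case (a) to the complete graph with loops, with
$$d=n,\qquad N=\tbinom n2,\qquad t=n^{1/\alpha}E,\qquad k=c_\alpha(n-1)E^{-\alpha}.$$
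Write $\rho_n(E)$ for the resulting intensity. It suffices to show that
$$c_\alpha E^{-1-\alpha}\rho_n(E)\to\varrho_\alpha(E).\tag{24}$$

The functions $\rho_n$ are locally equicontinuous, by (17) and uniform integrability. Lemmas 7 and 10 give $\mathbb E\,\xi([0,1))=\rho_n(E)+o(1)$. This holds locally uniformly in $E$, since the lemmas apply to arbitrary sequences of levels.

Tile a compact interval $I\subset(C_0,\infty)$ by these windows, which have length $E/k$. The expected fraction of the eigenvalues of $n^{-1/\alpha}H$ in $I$ is then
$$\int_Ic_\alpha E^{-1-\alpha}\rho_n(E)\,dE+o(1).$$
By Ben Arous and Guionnet [BAG], the expected empirical spectral measures converge weakly to the limiting spectral law. So every subsequential locally uniform limit of the left side of (24) is a continuous density for that law on $(C_0,\infty)$. Such a density is unique, and the Arzelà–Ascoli theorem gives (24). The limit is positive because $\rho_n\ge\frac12$. ∎
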